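\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pps}[thm]{Proposition}
\newtheorem*{thmB}{Theorem~\ref{thm:free}}
\theoremstyle{definition}
\newtheorem{prob}[thm]{Problem}
\renewcommand{\labelenumi}{(\roman{enumi})}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\mf}{\mathfrak}
\newcommand{\mc}{\mathcal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\cl}{cl}

\title{The conjugacy problem for universal lattices in type A}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The universal lattices are the groups $\mathrm{SL}_n(\mathbb Z[x_1,\dots,x_d])$. For $d=0$, their conjugacy problem was solved by Grunewald and Sarkisyan. We prove that it is solvable for $d=1$ and all $n$, and unsolvable for $d\ge3$ and all large $n$. Both halves rest on a reduction to additive equations twisted by ring endomorphisms. The algorithm also decides similarity of matrices over $\mathbb Z[t,t^{-1}]$ and $\mathbb F_q[x]$.
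\end{abstract}
\maketitle

\section{Introduction}

Given a group $G$, its \emph{conjugacy problem} asks for an algorithm that reads $g,g'\in G$ and reports whether
\[ g'=hgh^{-1}\quad\text{for some } h\in G. \]
For $\GL_n(\Z)$ and $\SL_n(\Z)$, such algorithms come from work of Grunewald~\cite{Gr} and Sarkisyan~\cite{Sa}.

Our first main theorem is about the \emph{universal lattices}
\[ \Gamma_{n,d}=\SL_n(\Z[x_1,\dots,x_d]). \]
For $n\geq3$ they are generated by finitely many elementary matrices~\cite{Su}. They map onto the elementary group over every $d$-generated commutative ring, and in particular onto many arithmetic lattices.

\begin{thm}\label{thm:main}
The following hold.
\begin{enumerate}
\item The conjugacy problem in $\Gamma_{n,1}=\SL_n(\Z[x])$ is solvable, uniformly in $n$.
\item There is $n_0$ such that the conjugacy problem in $\Gamma_{n,d}$ is unsolvable whenever $n\ge n_0$ and $d\ge3$. In fact, some unitriangular matrix has a non-recursive conjugacy class.
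\end{enumerate}
The same is true with $\GL_n$ in place of $\SL_n$.
\end{thm}

We do not settle the case $d=2$; Section~\ref{sec:final} explains why neither argument reaches it.

Part (i) is deduced from a statement about modules. Write $R=\Z[x]$. A \emph{finite algebra} is an associative unital $R$-algebra $A$ that is finitely generated as an $R$-module. We call $A$ \emph{generically split} if $A\otimes_R\Q(x)$ modulo its radical is a (possibly empty) product of matrix algebras over fields. Our main technical result is the following.

\begin{thm}\label{thm:free}
There is an algorithm which, given a generically split finite algebra $A$ and a finitely generated right $A$-module $P$, decides whether $P\cong A$.
\end{thm}

The centralizer of a matrix is generically split, and $A$ is allowed to have torsion and nilpotent elements. Hence Theorem~\ref{thm:free} decides similarity of matrices, and isomorphism of finitely generated modules, over every integral domain that is a finite algebra. Examples are $\Z[t,t^{-1}]$, $\F_q[x]$, and $\mc O_k[x]$ for a number field $k$.

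Our reduction has a parallel in work of Lins de Araujo and Santos Rego~\cite{LS}. They study twisted conjugacy in triangular groups by descending to the additive group of the base ring. There the twisted classes of a map $\varphi$ are the cosets of $\operatorname{im}(1-\varphi)$, and the maps that matter are built from ring automorphisms. We descend from ordinary conjugacy to membership in the image of an additive map built from ring \emph{endomorphisms}. The outcome depends on which endomorphisms occur. Over $\Z[x]$ one can work at one prime $p$ at a time, only $x\mapsto x^p$ occurs, and the equations can be solved. Over $\Z[x,y,z]$ all the endomorphisms $t\mapsto t^a$ of $\F_2[t,t^{-1}]$ occur together, and the equations simulate a computer. To make them occur we use the flip $t\mapsto t^{-1}$, which also underlies the Laurent polynomial examples of \cite[Section~6]{LS}.

Let us place this among earlier work. Grunewald and Segal~\cite{GS1,GS2} extended the solution for $\GL_n(\Z)$ to arithmetic and $S$-arithmetic groups over number fields. Practical algorithms for $\GL_n(\Z)$ are due to Eick, Hofmann and O'Brien~\cite{EHO} and to Bley, Hofmann and Johnston~\cite{BHJ}. The latter also pass from similarity to freeness of a module. On the negative side, Miller~\cite{Mil} and Bogopolski, Martino and Ventura~\cite{BMV} designed finitely generated linear groups with unsolvable conjugacy problem. Three questions arise.
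\begin{enumerate}
\item Is the conjugacy problem solvable in $\GL_n(K[x])$, for a field $K$?
\item Do the positive results extend to rings of Krull dimension two, such as $\Z[x]$, where the groups are no longer arithmetic?
\item Can the full group $\SL_n$ over a finitely generated commutative ring have unsolvable conjugacy problem?
\end{enumerate}
The first is part of \cite[Problem~7.4]{EHO}. For finite $K$, Grunewald and Iyudu~\cite{GI} treated $n=2$, and Theorem~\ref{thm:free} covers all $n$. Theorem~\ref{thm:main} answers the second question for $\Z[x]$, and the third. To our knowledge, the status of $\Gamma_{n,d}$ was unknown for every $n\geq 3$ and $d\ge1$.

\begin{prob}
Is the conjugacy problem in $\SL_n(\Z[x,y])$ solvable for all $n$? Is it solvable in $\Gamma_{3,d}$ for all $d$?
\end{prob}

Section~\ref{sec:aux} gathers auxiliary results and solves the additive equations. Section~\ref{sec:cft} draws what we need from the class field theory of arithmetic surfaces. Theorem~\ref{thm:free} is proved in Section~\ref{sec:proof} and applied in Section~\ref{sec:app}. Section~\ref{sec:neg}, which can be read on its own, constructs the undecidable examples. Section~\ref{sec:final} assembles Theorem~\ref{thm:main}.

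\section{Auxiliary results, and additive equations}\label{sec:aux}

Modules are finitely generated right modules, given by finite presentations. We use freely that linear algebra over $R$ is effective~\cite{BCM}. So are the computation of integral closures, radicals and maximal orders, and the arithmetic of global fields. An object that is known to exist, and can be recognized, is found by search. A \emph{basis element} of an $A$-module is a free generator. A prime of height one is \emph{vertical} if it contains a prime number.

\subsection{Projective modules}
For a ring $J$ without unit, put $J^+=\Z\oplus J$ and $K_0(J)=\ker(K_0(J^+)\to\Z)$. Suppose $J$ is an ideal of a ring $A$. A \emph{framed module} is a projective $A$-module $F$ with a basis of $F/FJ$, say of size $m$. We recall some facts from \cite[\S\S2--4]{Mi} and~\cite{Ba}.

Patching $F$ with $\Z^m$ gives a projective $J^+$-module $F^+$ with $F^+\otimes_{J^+}A=F$, and every projective $J^+$-module arises in this way. It is free if and only if the frame lifts to a basis of $F$. We write $[F]=[F^+]-m\in K_0(J)$. Changing the frame by $u\in\GL_m(A/J)$ adds $\partial u$ to $[F]$, where $\partial$ is the boundary homomorphism. Finally, $K_0(M_m(J))=K_0(J)$, and by excision
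\[ K_0(J)=\ker\bigl(K_0(A\times_{A/J}A)\to K_0(A)\bigr). \]

\begin{lem}\label{lem:cancel}
Let $D$ be a commutative ring whose finitely generated subrings have Krull dimension at most two. Then stably free $D$-modules are free. Every projective module of constant rank at least two is the sum of a free module and a module of rank two.
\end{lem}

\begin{proof}
We may assume $D$ finitely generated. The second claim is Serre's splitting theorem. The first follows from determinants in rank one, and from Bass cancellation in rank greater than $\dim D$; see~\cite{Ba}. The remaining case is Vaserstein's theorem \cite[Corollary~18.1.2]{VS}: over a finitely generated ring of dimension $d\geq2$, the elementary group is transitive on unimodular rows of length $d+1$.
\end{proof}

\subsection{Orders}

\begin{lem}\label{lem:O}
Let $O$ be the integral closure of $R$ in a finite extension $K$ of $\Q(x)$.
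\begin{enumerate}
\item Inverting all primitive polynomials of $R$ turns $O$ into a principal ideal domain.
\item One can compute generators of $O^\times$, and decide whether an invertible ideal of $O$ is principal.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The localization is a Dedekind domain whose primes are the vertical ones. Let $\mf b$ be an ideal and $0\ne b_1\in\mf b$. Let $n$ be the product of the prime numbers above which $b_1$ fails to generate $\mf b$, and let $b_2\in\mf b$ generate $\mf b$ at all primes above $n$. Choose $\Phi\in\Z[x,Y]$ with coprime coefficients and $\Phi(x,b_2/b_1)=0$, and take $k>\deg_x\Phi$. Then $\Phi(x,-nx^k)$ is nonzero modulo every prime $p\nmid n$. So $b_2+nx^kb_1$ generates $\mf b$ at every prime.

(ii) Let $k$ be the field of constants of $K$. The relations among finitely many points of the Jacobian of $K/k$ can be computed~\cite{Ma}. Apply this to divisors supported on the poles of $x$ and on the given ideal $\mf b$. We learn whether $\mf b\otimes\Q$ is principal. If so, we obtain $f_0,\dots,f_r$ such that its generators are the functions $cf_0f_1^{n_1}\cdots f_r^{n_r}$ with $c\in k^\times$. Generating $\mf b$ at the vertical primes forces $c$ to be a unit outside an explicit finite set of places. It then amounts to linear equations in finitely many exponents. The case $\mf b=O$ gives the units.
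\end{proof}

\begin{lem}\label{lem:global}
Let $Z$ be a ring of $S$-integers of a global field $k$, and $\Lambda$ a maximal $Z$-order in a central simple $k$-algebra.
\begin{enumerate}
\item One can decide whether a $\Lambda$-lattice has a basis element.
\item In characteristic zero, one can compute generators of $\Lambda^\times$.
\item Given $0\ne f\in Z$, one can compute generators of $\Lambda^\times$ modulo
$\Omega(f)=\{u\in1+f\Lambda\mid\Nrd u=1\}$.
\end{enumerate}
\end{lem}

\begin{proof}
First, one can decide whether a coset of a full $Z$-lattice contains an element of given reduced norm $z\neq0$. If the norm-one group is compact at all places in $S$, this is a bounded search. Otherwise, use the Hasse--Schilling norm theorem and strong approximation \cite{Re,PR,Pr}. They show that a solution exists exactly when $z$ is positive at the ramified real places and there are local solutions outside $S$. Local solutions exist outside an explicit finite set of places. At each remaining place, Hensel's lemma and compactness decide the question, because the hypersurface $\Nrd=z$ is smooth.

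Let $n$ be the degree of the algebra. A full right ideal is principal if and only if it contains an element whose reduced norm generates the reduced norm of the ideal. Modulo $(Z^\times)^n$ there are finitely many candidates for that norm, which gives (i). For (iii), let $z$ run over representatives of $Z^\times/(Z^\times)^n$. Take generators of $Z^\times$, together with one element of norm $z$ from each coset of $f\Lambda$ in $\Lambda$ that has one.

For (ii), write $\Lambda=\Lambda_0Z$ with $\Lambda_0$ a maximal order over the integers of $k$. Consider the right $\Lambda_0$-lattices $L$ with $LZ=\Lambda$, and join two if one is maximal in the other. This graph is connected and locally finite. The orbits of $\Lambda^\times$ on it are the isomorphism classes. They are finite in number by Jordan--Zassenhaus, and are distinguished by (i) applied to $\Hom(L,L')$. The stabilizers are arithmetic groups, whose generators are computed in~\cite{GS1}. Exploring the quotient graph therefore yields generators of $\Lambda^\times$.
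\end{proof}

\subsection{Equations twisted by Frobenius}
A \emph{$p$-operator} is an additive endomorphism of $R$ of the form $g(x)\mapsto\sum_\nu a_\nu(x)g(x^{p^\nu})$. These form a ring. The elimination used next is familiar from the study of additive polynomials; compare \cite{DK,PZ}.

\begin{lem}\label{lem:frob}
One can decide whether a finite system $\sum_iL_{li}(g_i)\equiv b_l \pmod{p^\kappa}$, with $p$-operators $L_{li}$ and $b_l\in R$, has a solution in $R$.
\end{lem}

\begin{proof}
Consider one equation $\sum L_i(g_i)=b$ over $\F_p[x]$. We claim that its solution set is a computable finite union of sets $\{c+\Theta(y)\}$, where $\Theta$ is a matrix of $p$-operators and $y$ runs over all tuples of polynomials.

Unknowns with $L_i=0$ are free, so discard them. Let $a_ig^{q_i}$ be the leading term of $L_i(g)$, and put $q=\max q_i$ and $\Pi(g)=\sum a_ig_i^{q_i}$. Writing $g_i=\sum_{c<q/q_i}x^cg_{ic}^{q/q_i}$ gives $\Pi(g)=\sum a_ix^{cq_i}g_{ic}^q$.

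If the $a_ix^{cq_i}$ are linearly independent over $\F_p(x^q)$, Cramer's rule gives $\deg\Pi(g)\geq\max_i q_i\deg g_i-C$ with $C$ computable. This bounds the degrees of all solutions.

Otherwise we find a nonzero root $(r_i)$ of $\Pi$. Say $r_1\ne0$ and $q_1\geq q_i$ whenever $r_i\neq0$. Substitute
\[ g_1=\rho+r_1y_1,\qquad g_i=y_i+r_iy_1^{q_1/q_i}\quad(i>1), \]
where $\rho$ runs over the residues modulo $r_1$. This removes the leading term in the first unknown and leaves the other operators unchanged. The claim follows by induction.

Now treat the equations modulo $p$ one after another, substituting each time. Lift each resulting parametrization to $R$ and put $g=c+\Theta(y)+pg'$. All coefficients of the new system in $(y,g')$ are divisible by $p$. Divide by $p$ and induct on $\kappa$.
\end{proof}

Let $\mf k$ be a nilpotent ideal of a finite algebra. A finite list of its elements is \emph{full} if it contains $R$-module generators of every power $\mf k^i$. Filtering by these powers shows that the elements $1-x^an$, with $a\geq0$ and $n$ in the list, generate the group $1+\mf k$.

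For a polynomial $\chi(y)$ with $\chi(0)=1$, define $\chi^{(k)}$ by $\chi^{(k)}(y^k)=\prod_{\zeta^k=1}\chi(\zeta y)$. Its coefficients are integral polynomials in those of $\chi$. If $\chi(y)=\det(1-yn)$, then $\chi^{(k)}(y)=\det(1-yn^k)$.

\begin{pps}\label{pps:member}
Let $C$ be a commutative finite algebra of dimension at most one, with nilradical $\mf n$. Let $\chi_1,\dots,\chi_l\in1+y\mf n[y]$, and let $V$ be the group generated by all $\chi_j(x^a)$ with $a\geq0$. Assume that $\chi_j^{(k)}(f)\in V$ for all $k\geq1$ and $f\in R$. Given $c\in C^\times$ and a finitely generated subgroup $\Gamma\le C^\times$, one can decide whether $c\in\Gamma V$.
\end{pps}

\begin{proof}
The ring $C/\mf n$ embeds in a product of global and finite fields, where multiplicative relations can be computed. So we may assume that $c$ and $\Gamma$ lie in $1+\mf n$.

Write $\mf n=\tilde{\mf n}/\mf k$, where $\tilde{\mf n}$ is the augmentation ideal of a truncated polynomial ring over $R$. Lift $c$, the generators of $\Gamma$, and the $\chi_j$. Add to the $\chi_j$ the polynomials $1-yn$, for $n$ in a full list for $\mf k$. This replaces $V$ by its preimage and preserves the assumption on $V$. The logarithm now embeds $1+\tilde{\mf n}$ in a free $\Q[x]$-module, and we use additive notation.

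Write $-\log\chi_j(y)=\sum_{k\le b}v_{jk}y^k/k$, and set $v_{jk}=0$ for $k>b$. Then $V$ contains the vectors
\[ w_{jk}(f)=-\log\chi_j^{(k)}(f)=\sum_i v_{j,ki}f^i/i, \]
and is generated by the $w_{j1}(x^a)$. Descending induction on $k$ gives $(b!)^{b-k}Rv_{jk}\subseteq V$. With $V_0=\sum Rv_{jk}$ and $e=(b!)^b$, we get
\[ eV_0\subseteq V\subseteq e^{-1}V_0. \]
A Gr\"obner basis computes the elements of $V_0$ of bounded degree. Hence we can compute $\{\gamma\in\Gamma\mid c-\gamma\in e^{-1}V_0\}$. This set is empty or a coset of a subgroup $\Gamma_0$, and $e^2\Gamma_0\subseteq V$. It therefore suffices to test finitely many elements of $e^{-1}V_0$ for membership in $V$. This can be done in $V\otimes\Z_{(p)}$, for each prime $p\mid e$.

Following Cartier's $p$-typical decomposition, put $w'_{jk}(f)=\sum_\nu v_{j,kp^\nu}f^{p^\nu}/p^\nu$. Then $w_{jk}(f)=\sum_{p\nmid d}w'_{j,kd}(f^d)/d$, and this triangular system is invertible over $\Z_{(p)}$. So the $w'_{jk}(x^a)$ span $V\otimes\Z_{(p)}$, which thus consists of the vectors
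\[ \sum_{j,k,\nu}p^{-\nu}v_{j,kp^\nu}\,g_{jk}(x^{p^\nu}),\qquad g_{jk}\in\Z_{(p)}[x]. \]
Membership may be tested in $e^{-1}V_0/p^\kappa e^{-1}V_0$, where $p^\kappa$ is the $p$-part of $e^2$. A presentation of this module turns the test into a system as in Lemma~\ref{lem:frob}.
\end{proof}

\section{The theorem of Wiesend}\label{sec:cft}

A projective module on an arithmetic surface has, besides its determinant, an invariant in a group of zero-cycles. Such groups are described by the class field theory of Bloch, Kato and Saito~\cite{KaS}. We need the form due to Wiesend~\cite{Wi}, as completed by Kerz and Schmidt~\cite{KS1}. A \emph{curve} is an integral closed subscheme of dimension one, and $Z_0(U)$ is the free abelian group on the closed points of $U$.

\begin{thm}[Wiesend]\label{thm:W}
Let $U$ be a connected regular scheme, separated, flat and of finite type over $\Z$. Let $\gamma\colon Z_0(U)\to G$ be a surjective homomorphism. For each curve $C\subset U$, let $T_C$ be a set of places of $k(C)$ without centre on $C$. Suppose that $\gamma(\dv f)=0$ whenever $f\in k(C)^\times$ is sufficiently close to $1$ at the places in $T_C$.

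Then $G$ is finite, and there is an \'etale Galois cover of $U$ with group $G$ in which $\gamma(z)$ is the Frobenius of $z$. Over each $C$, the cover splits completely at the places outside $T_C$ that have no centre on $C$.
\end{thm}

To obtain this from \cite[Theorem~8.1]{KS1}, recall that the class group $\mc C_U$ is
\[ Z_0(U)\oplus\bigoplus_{C}\bigoplus_{v}k(C)_v^\times \]
modulo the images of all $k(C)^\times$, where $v$ runs over the places without centre on $C$. The cited theorem says that the open subgroups of $\mc C_U$ have finite index, and correspond under reciprocity to the finite abelian \'etale covers. By weak approximation on each curve, $\gamma$ extends to a continuous map from $\mc C_U$ to the discrete group $G$, trivial on $k(C)_v^\times$ for $v\notin T_C$.

\subsection{Covers that split at infinity}
Let $O\subset K$ be as in Lemma~\ref{lem:O}, and let $U$ be a nonempty regular open subset of $X=\Spec O$. Let $L/K$ be a finite abelian extension, \'etale over $U$. We call it \emph{admissible for $U$} if, over every curve $C\subset U$, it splits completely at all places of $k(C)$ without centre on $X$.

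By~\cite{Li} and further blow-ups, we can construct a regular projective model $Y\to\mathbb P^1_\Z$ of $K$ that contains the regular locus of $X$. We arrange that the preimage $Y_\infty$ of the section $x=\infty$ has regular components. The next proof detects ramification along curves, an idea taken from~\cite{KS2}.

\begin{lem}\label{lem:adm}
The extension $L/K$ is admissible for $U$ if and only if
\begin{enumerate}
\item it is unramified along every prime divisor of $Y$ that meets $Y_\infty$,
\item it splits completely at the generic points of $Y_\infty$, and
\item all preimages of real points of $U$ are real.
\end{enumerate}
In particular, admissibility is decidable.
\end{lem}

\begin{proof}
The non-archimedean places without centre on $X$ are those centred on $Y_\infty$. Assume (i)--(iii). By purity the cover is \'etale near $Y_\infty$, and by (ii) it splits over every closed point of $Y_\infty$. Hensel's lemma and (iii) give admissibility.

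Conversely, let $L$ be admissible. Then (iii) holds, because real algebraic points are dense in $U(\mathbb R)$. Let $E$ be a prime divisor through a closed point $z\in Y_\infty$. After blowing up points of $Y_\infty$, there are local parameters $u,w$ at $z$ with $E=\{u=0\}$. For large $N$, the equation $u=w^N$ defines a curve $C_N\subset U$. It has a place $v_N$ centred at $z$, with uniformizer $w$ and residue field $k(z)$. This place splits completely.

Let $\nu\colon K^\times\to\Z^2$ be the rank two valuation given by $E$ and $z$, with $\nu(u)=(1,0)$ and $\nu(w)=(0,1)$. If $\nu(c)=(a,b)$, then $v_N(c|_{C_N})=Na+b$ for large $N$. Suppose that $L$ ramifies along $E$. Then either the ramification index exceeds one, or the residue extension is inseparable and hence ramified at $z$. In both cases some $\pi\in L$ has value $(\alpha,\beta)\notin\Z^2$ under an extension of $\nu$. Compare the Newton polygons of its characteristic polynomial for $\nu$ and $v_N$. For large $N$, the restriction of that polynomial to $C_N$ has a root of valuation $N\alpha+\beta$. Since $v_N$ splits, all these numbers are integers. This contradiction proves (i).

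Finally, let $E$ be a component of $Y_\infty$. The places $v_N$ show that every closed point of $E$ splits, and Chebotarev's theorem gives (ii).

Conditions (i) and (ii) are checked by normalization, and (iii) by Tarski's algorithm.
\end{proof}

\subsection{Framed modules with trivial determinant}
For a nonzero ideal $\mf a$ of $O$, let $\Sigma(\mf a)$ be the kernel of $\det\colon K_0(\mf a)\to\operatorname{Pic}(\mf a^+)$. Lemma~\ref{lem:cancel} applies to $\mf a^+\subset\Z\times O$.

\begin{pps}\label{pps:sigma}
Let $s=hs_0$, where $h$ is a positive integer, $s_0\in R$ is non-constant, and $O[1/s_0]$ is regular. Then $\Sigma(sO)$ is finite, and one can decide whether a given element of it is zero. Moreover, the map $\Sigma(sO)\to K_0(s_0O)$ is injective.
\end{pps}

\begin{proof}
Put $U=\Spec O[1/s]$ and $D=O\times_{O/s}O$, and view $U$ inside the first copy of $X$ in $\Spec D$. Modules of finite length supported in $U$ have finite projective dimension over $D$. This defines $\cl\colon Z_0(U)\to K_0(sO)$.

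\emph{Step 1: Theorem~\ref{thm:W} applies to $\cl$.} Let $C\subset U$ be a curve, with prime ideal $\mf p\subset O$, and let $T_C$ consist of the places centred on $V(s)$. Choose $g$ with $gO=\mf p\cap\mf q$ and $\mf q\not\subseteq\mf p$. Let $a\in(1+s\mf q)\setminus\mf p$. The module $O/(\mf p,a)=O/(g,a)$ is resolved by the Koszul complex of $(g,g),(a,1)\in D$. Hence $\cl(\dv_Ca)=0$. Every function on $C$ that is close to $1$ at the places centred on $V(s\mf q)$ is a quotient of two such elements $a$.

Repeat this with an element $g'$ that generates $\mf p$ at the finitely many points of $C\cap V(\mf q)$. By weak approximation, a function close to $1$ at $T_C$ is the product of a function covered by $g$ and one covered by $g'$. So the image of $\cl$ is the Galois group of an admissible extension $L_0/K$, and $\cl$ is its Artin map.

\emph{Step 2: representing classes by cycles.} Let $\xi\in\Sigma(sO)$. By Lemma~\ref{lem:cancel}, $\xi=[F]$ for a module $F$ of rank two with frame $e_1,e_2$. By general position~\cite{EE}, $e_1$ lifts to an element $v\in F$ whose zero scheme is finite. Let $Z\in Z_0(U)$ be its cycle. As the framed determinant is trivial, the Koszul complex of $(v,e_1)$ over $D$ gives $\xi=-\cl(Z)$. Thus $\Sigma(sO)$ is finite. We can find $F$, $v$ and $Z$ by search.

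\emph{Step 3: the word problem.} Suppose $\xi=0$. By Lemma~\ref{lem:cancel} the frame lifts to a basis, in which $v=(a,b)$ with $a\equiv1 \pmod s$. Then $Z$ is an integral combination of the cycles $\dv_Cb$, where $C$ runs over the components of $V(a)$. These curves lie in $U$ and are closed in $X$. By Artin reciprocity for $k(C)$, the Artin symbol of $Z$ is trivial in every admissible extension.

If $\xi\ne0$, the symbol of $Z$ is non-trivial in $L_0$. So we search in parallel for a basis lifting the frame and for an admissible extension that detects $Z$. Exactly one search succeeds.

\emph{Step 4: injectivity.} A vertical prime divisor of $X$ is finite over an affine line, so its closure in $Y$ meets $Y_\infty$. By Lemma~\ref{lem:adm} and purity, $L_0$ is \'etale over $\Spec O[1/s_0]$ and admissible for it. If $\xi$ vanishes in $K_0(s_0O)$, then Step~3 for $s_0$ shows that $Z$ has trivial symbol in $L_0$. Hence $\xi=0$.
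\end{proof}

\section{Restatement and proof of Theorem~\ref{thm:free}}\label{sec:proof}

\begin{thmB}
Given a generically split finite algebra $A$ and an $A$-module $P$, one can decide whether $P$ has a basis element.
\end{thmB}

Projectivity is tested by linear algebra, so assume that $P$ is projective. Factoring out a nilpotent ideal of $A$ then does not change the answer.

\subsection{Reduction to a ring of dimension one}
Let $\pi\colon A\to\prod_iM_{m_i}(K_i)$ be the map to the semisimple quotient of $A\otimes\Q(x)$. Some nonzero $g\in R$ kills a power of $\ker\pi$. After factoring out the nilpotent ideal $g\ker\pi$, we have $g\ker\pi=0$. Then $\pi$ is injective on $gA$.

Let $O_i$ be the integral closure of $R$ in $K_i$, and put $O=\prod O_i$ and $M=\prod M_{m_i}(O_i)$. The algebra $A$ preserves an $O_i$-lattice in $K_i^{m_i}$, which becomes free over the localization in Lemma~\ref{lem:O}(i). After a change of basis we can therefore choose $s=hs_0\in gR$, with $h$ a positive integer and $s_0$ primitive and non-constant, such that
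\begin{equation}\label{eq:s}
s_0\pi(A)\subseteq M,\qquad sM\subseteq\pi(gA),\qquad O[1/s_0]\text{ is regular}.
\end{equation}
The last condition can be met because $\Spec O$ has finitely many singular points. Identifying $sM$ with its preimage in $gA$, we have inclusions of rings
\[ s^2A\subseteq sM\subseteq A. \]

Put $B=A/s^2A$. A basis element $\bar p$ of $P/s^2P$ is a frame, so it defines a class in $K_0(s^2A)$. Let $\delta(\bar p)$ be the image of this class in $K_0(sM)=K_0(sO)$. Then $\delta(\bar pu)=\delta(\bar p)+\partial u$ for a homomorphism $\partial\colon B^\times\to K_0(sO)$.

\begin{lem}\label{lem:red}
The module $P$ has a basis element if and only if $P/s^2P$ has a basis element $\bar p$ and $\delta(\bar p)\in\partial(B^\times)$.
\end{lem}

\begin{proof}
The condition says that some frame has $\delta=0$. This holds for a frame that lifts to a basis. Conversely, suppose $\delta(\bar p)=0$, and put $Q=P^+\otimes_{(s^2A)^+}(sM)^+$. Under Morita equivalence, $Q$ corresponds to framed $O_i$-modules of rank $m_i$ and class zero. Their frames lift to bases by Lemma~\ref{lem:cancel}. So $Q$ is free, and hence so is $P=Q\otimes_{(sM)^+}A$.
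\end{proof}

The algebra $A$ preserves a lattice over each localization of $O$ at a prime of height one. As $O$ is normal, $\det\pi(a)$ lies in $O$. For $r\in R$, its class modulo $r$ depends only on $a$ modulo $rA$. So we have a multiplicative map $\det\colon B\to O/s$, and likewise on $B[y]$.

Let $\partial_O\colon(O/s)^\times\to K_0(sO)$ be the boundary map of $O$. Its kernel is the image of $O^\times$, and its image meets $\Sigma=\bigoplus\Sigma(sO_i)$ trivially.

\begin{lem}\label{lem:sig}
The homomorphism $\sigma=\partial-\partial_O\circ\det$ takes values in $\Sigma$. It vanishes on the units in $1+s_0^2B$.
\end{lem}

\begin{proof}
Let $a\in A$ lift $u\in B^\times$. Then $\partial u$ is represented by the lattices in $K_i^{m_i}$ that equal $\pi(a)O_i^{m_i}$ along $V(s)$ and $O_i^{m_i}$ elsewhere, framed by the columns of $\pi(a)$. Their determinant is $O$ with the frame $\det u$. So $\sigma(u)\in\Sigma$.

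If $u\in1+s_0^2B$, its boundary vanishes in $K_0(s_0^2A)$. Since $\pi(s_0^2A)\subseteq s_0M$ by~\eqref{eq:s}, both $\partial u$ and $\partial_O\det u$ vanish in $K_0(s_0O)$. Proposition~\ref{pps:sigma} gives $\sigma(u)=0$.
\end{proof}

\subsection{The units of $B$}
Let $N$ be the largest nilpotent ideal of $B$, and put $\Lambda=B/N$. As $B$ has dimension at most one, $\Lambda$ has finite index in a product $\tilde\Lambda=\prod\Lambda_j$. Each $\Lambda_j$ is a finite simple ring or a maximal order as in Lemma~\ref{lem:global}. For monic $f\in R$, let $\Omega(f)\leq\tilde\Lambda^\times$ be the product of the groups from Lemma~\ref{lem:global}(iii), taken over the infinite factors of positive characteristic.

This group need not be finitely generated. The next lemma allows us to ignore it.

\begin{lem}\label{lem:lift}
One can find a monic $f$ such that every element of $\Omega(f)$ is the image of some $u\in B^\times$ with $\partial u=0$.
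\end{lem}

\begin{proof}
We treat one prime $p\mid h$ at a time. Let $p^\kappa$ be the $p$-part of $h^2$. The localization $B_p$ of $B$ at $pR$ is Artinian. Its semisimple quotient $S_p$ is spanned by the infinite $\Lambda_j$ of characteristic $p$.

Choose a monic $f_0$ that kills the finite $\Lambda_j$ and the largest finite submodule of $B$. The ideal $T=f_0(s^2/p^\kappa)B$ embeds in $B_p$, spans it, and maps to zero in all other factors $\Lambda_j$. It suffices to find lifts $u\in1+T$ whose images lie in $[B_p^\times,B_p^\times]$. Indeed, $\sigma(u)=0$ by Lemma~\ref{lem:sig}. Moreover, $\det u=1$ at each minimal prime of $O/s$, whether or not it contains $p$. Since $O$ is normal, $\det u=1$.

\emph{Step 1: lifting $S_p$.} Choosing a separating element in each factor of its centre makes $S_p$ a separable $\F_p(t)$-algebra. It lifts to a separable algebra $\mc A$, free of finite rank over $W_0=(\Z/p^\kappa)[t]_{(p)}$; see~\cite{Az}. This $\mc A$ is Azumaya over its centre $W$. As a bimodule, $\mc A$ is a summand of $\mc A\otimes_{W_0}\mc A$. The latter is the cokernel of the injective map $t\otimes1-1\otimes t$ on $\mc A\otimes_{\Z/p^\kappa}\mc A$. So $\mc A$ has Hochschild dimension at most one over $\Z/p^\kappa$. Hence $\mc A\to S_p$ lifts to a ring homomorphism $\theta\colon\mc A\to B_p$, which we find by search.

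\emph{Step 2: elements of $\mc A$ of reduced norm one are products of commutators.} Modulo $p$ this is Wang's theorem on the vanishing of $SK_1$ over global fields. Suppose $\Nrd(1+p^ia)=1$ with $1\le i<\kappa$. Modulo $p$, the element $a$ has reduced trace zero, so it is a sum of terms $cbc^{-1}-b$. Then $1+p^ia$ is a product of commutators $[c,1+p^ib]$ modulo $p^{i+1}$. Now induct on $i$.

\emph{Step 3: controlling denominators.} Fix $e\in\mc A$ of reduced trace one. Given $a\in\mc A$, put
\[ u_1=1+a,\qquad \varepsilon_i=\Nrd(u_i)-1,\qquad u_{i+1}=u_i(1-\varepsilon_ie). \]
Then $\varepsilon_{i+1}\in\varepsilon_i^2W$. If $1+a$ has reduced norm one modulo $p$, it follows that $u_\kappa\equiv1+a\pmod p$ and $\Nrd u_\kappa=1$.

Let $\tilde x\in W$ lift $x$. As $\theta(\tilde x)-x$ is nilpotent, $\theta(\tilde x^q)=x^q$ for a large power $q$ of $p$. Letting $x^q$ act as $\tilde x^q$ makes $\mc A$ free of finite rank over $(\Z/p^\kappa)[x^q]_{(p)}$, and makes $\theta$ linear. Now $\theta(u_\kappa)-1$ is a polynomial without constant term in the coordinates of $a$. Choose a monic $f_1\in\Z[x^q]$ that multiplies all its coefficients into $T$. Then $\theta(u_\kappa)\in1+T$ whenever the coordinates of $a$ lie in $f_1\Z[x^q]$. Such $a$ reduce to a full $\F_p[x^q]$-lattice in $S_p$. For a suitable monic $f$, this lattice contains $f\Lambda_j$ for every $\Lambda_j\subset S_p$.
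\end{proof}

\begin{pps}\label{pps:B}
One can decide whether $P/s^2P$ has a basis element. One can also compute $u_1,\dots,u_k\in B^\times$ such that $\partial(B^\times)$ is generated by the $\partial u_i$ and $\partial(1+N)$.
\end{pps}

\begin{proof}
Choose an ideal $\mf m$ of finite index in $R$ with $\mf m\tilde\Lambda\subseteq\Lambda$. Replacing the polynomial $f$ of Lemma~\ref{lem:lift} by a multiple, assume $f\in\mf m$. Lemma~\ref{lem:global} gives generators of $\tilde\Lambda^\times/\Omega(f)$. The subgroup $\Lambda^\times/\Omega(f)$ is defined by a condition modulo $\mf m$, so Schreier's method gives generators for it. Let the $u_i$ be lifts of these. Lemma~\ref{lem:lift} proves the second claim.

For the first, we may pass to $P'=P\otimes_A\Lambda\subseteq\tilde P=P\otimes_A\tilde\Lambda$. Lemma~\ref{lem:global}(i) decides whether $\tilde P$ has a basis element $\tilde p$. If it does, the basis elements of $P'$ are those $\tilde pu$, with $u\in\tilde\Lambda^\times$, whose $\Lambda$-span agrees with $P'$ modulo $\mf m\tilde P$. We know the image of $\tilde\Lambda^\times$ in $\tilde\Lambda/\mf m\tilde\Lambda$, so this is a finite check.
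\end{proof}

\subsection{Concluding the proof of Theorem~\ref{thm:free}}
By Lemma~\ref{lem:red} and Proposition~\ref{pps:B}, it remains to decide whether $\delta=\delta(\bar p)$ lies in $\partial(B^\times)$. For this, the invertible $O$-module underlying $\det\delta$ must be free, which Lemma~\ref{lem:O}(ii) decides. If it is, we can write $\delta=\partial_Oc+\xi$ with $c\in(O/s)^\times$ and $\xi\in\Sigma$. The question becomes whether some $u\in B^\times$ satisfies
\begin{equation}\label{eq:last}
\sigma(u)=\xi\qquad\text{and}\qquad\det u\in cO^\times.
\end{equation}

Let $(n_j)$ be a full list for $N$. Let $\Delta\leq\Sigma$ be generated by the $\sigma(1+x^an_j)$ with $a<2\deg s_0$. We claim that $\Delta=\sigma(1+N)$. By Lemma~\ref{lem:sig} we may work with the image $\bar N$ of $N$ in $B/s_0^2B$. If $\sigma(1+\bar N^{i+1})\subseteq\Delta$, then $\sigma$ induces an additive map $\bar N^i/\bar N^{i+1}\to\Sigma/\Delta$. Since $s_0$ is primitive, the chosen $x^an_j$ with $n_j\in N^i$ span the source modulo every prime number. So this map factors through a divisible group, and it vanishes because $\Sigma$ is finite. The claim follows by descending induction.

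Proposition~\ref{pps:sigma} lets us compute the exponent $e$ of $\Delta$. Since $(1+e^2y)^{1/e}\in\Z[[y]]$, the map $\sigma$ vanishes on $1+N'$, where
\[ N'=e^2N+(N\cap s_0^2B). \]
This ideal has finite index in $N$. Add coset representatives of $1+N'$ in $1+N$ to the list $u_1,\dots,u_k$. In \eqref{eq:last} we then need only consider $u\in u_1^{a_1}\cdots u_k^{a_k}(1+N')$.

The first condition restricts $(a_i)$ to the empty set or to a computable coset in $\Z^k$. The second then takes the form $c'\in\Gamma\det(1+N')$, with $\Gamma\leq(O/s)^\times$ finitely generated. This is decided by Proposition~\ref{pps:member}, applied to the polynomials $\det(1-yn)$ for $n$ in a full list for $N'$. These are units of $(O/s)[y]$, so their non-constant coefficients are nilpotent. The assumption on $V=\det(1+N')$ holds because $fn^k\in N'$. \qed

\section{Applications of Theorem~\ref{thm:free}}\label{sec:app}

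\begin{pps}\label{pps:app}
Let $D$ be an integral domain that is a finite algebra. One can decide whether two square matrices over $D$ are similar, and whether two finitely generated $D$-modules are isomorphic.
\end{pps}

This includes $\Z[t,t^{-1}]$, with $x=t+t^{-1}$.

\begin{proof}
Matrices are similar when the associated $D[X]$-modules are isomorphic. So in both cases we compare two modules $E$ and $E'$. Put $A=\End(E)$ and $P=\Hom(E,E')$. If $E\cong E'$, the basis elements of $P$ are exactly the isomorphisms. It thus suffices to decide whether a basis element exists and, if so, to find one and test it.

The algebra $A\otimes\Q(x)$ is zero, or the endomorphism algebra of a finite-dimensional module over $K$ or $K[X]$, where $K$ is the fraction field of $D$. By the structure of modules over a principal ideal domain, $A$ is generically split.
\end{proof}

\begin{pps}\label{pps:cong}
Let $A$ be a generically split finite algebra and $\mf m\subset R$ an ideal of finite index. The image of $A^\times$ in $A/\mf mA$ is computable.
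\end{pps}

\begin{proof}
For a unit $c$ of $A/\mf mA$, put $P_c=\{(f,a)\in R\times A\mid a\equiv cf \bmod \mf mA\}$. Then $P_1$ is a generically split finite algebra, and $P_c$ is a right $P_1$-module. If $c$ lifts to $a\in A^\times$, then $(1,a)$ is a basis element. Conversely, $P_c$ generates $R\times A$ as a right ideal. So a basis element $(f,a)$ has $f=\pm1$ and $a\in A^\times$, and $fa$ lifts $c$.
\end{proof}

\section{Some groups that do not have solvable conjugacy problem}\label{sec:neg}

We now turn to three variables and prove the following.

\begin{pps}\label{pps:neg}
There are $n_1$ and a computable sequence $\gamma_0,\gamma_1,\dots$ of unitriangular $n_1\times n_1$ matrices over $\Z[x,y,z]$, together with a non-recursive set $\mc N$ of positive integers, such that the following holds. For $n\geq1$ and any identity matrix $\mathbf 1$, the matrices $\gamma_n\oplus\mathbf 1$ and $\gamma_0\oplus\mathbf 1$ are similar if and only if $n\in\mc N$.
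\end{pps}

\subsection{Undecidable twisted classes in $\F_2[t,t^{-1}]$}
Given positive rationals $q_1,\dots,q_l$, define $\psi\colon\Z\to\Z$ by $\psi(n)=q_in$ for the least $i$ with $q_in\in\Z$, and $\psi(n)=0$ if there is no such $i$. Conway~\cite{Co} showed that such lists simulate arbitrary register machines. So we can fix one for which
\[ \mc N=\{n\geq1\mid\psi^i(n)=0\text{ for some }i\} \]
is not recursive. Let $m$ be a common denominator of the $q_i$. There are integers $a_r,b_r$ with $\psi(mk+r)=a_rk+b_r$ for $0\leq r<m$ and $k\in\Z$.

Let $\Psi$ be the additive endomorphism $t^n\mapsto t^{\psi(n)}$ of $\F_2[t,t^{-1}]$. For $n\geq1$,
\begin{equation}\label{eq:twist}
t^n-1\in\operatorname{im}(1-\Psi)\iff n\in\mc N.
\end{equation}
If $n\in\mc N$, this is a telescoping sum. Otherwise, add up the coefficients at those exponents whose orbit avoids $0$. This functional is $\Psi$-invariant and takes the value $1$ on $t^n-1$.

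\subsection{The algebra of the flip}
Let $f\mapsto\bar f$ denote the flip $t\mapsto t^{-1}$, and define
\[ H=\Z[t,t^{-1}]\oplus\Z[t,t^{-1}]\,j,\qquad jf=\bar fj,\qquad j^2=2. \]
This ring is free of rank four over the central subring $\Z[\tau]$, where $\tau=t+t^{-1}$. It has no zero divisors, because $jH=Hj$, the quotient $H/jH=\F_2[t,t^{-1}]$ is a domain, and $\bigcap j^iH=0$. Consequently
\begin{equation}\label{eq:units}
H[x]^\times=H^\times.
\end{equation}
Every $1+t^kj$ is a unit, since $(1+t^kj)(1-t^kj)=-1$.

Define ring endomorphisms of $H$ by
\[ \alpha_r(t)=t^m,\quad\alpha_r(j)=t^rj,\qquad\beta_r(t)=t^{a_r},\quad\beta_r(j)=t^{b_r}j. \]
They send $t^kj$ to $t^nj$ and $t^{\psi(n)}j$ respectively, where $n=mk+r$. So an element $d\in\F_2[t,t^{-1}]$ lies in $\operatorname{im}(1-\Psi)$ if and only if
\begin{equation}\label{eq:ab}
dj=\sum_r\bigl(\alpha_r(f_rj)+\beta_r(f_rj)\bigr)\quad\text{in }H/2H
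\end{equation}
for some $f_r\in\F_2[t,t^{-1}]$.

Let $T_a$ be the integral polynomial with $T_a(\tau)=t^a+t^{-a}$. Let $L$ be the product of $m$ copies of $H[x]$, indexed by $r$. We let $y$ act on the $r$-th copy as
\[ (\tau-T_m(x))(\tau-T_{a_r}(x)). \]
Then $L$ is a $\Z[x,y]$-algebra, free of rank $8m$.

Define ring homomorphisms $\rho_1,\dots,\rho_{2m}\colon L\to H/2H$ as follows. Project to the $r$-th copy, apply $\alpha_r$ or $\beta_r$ to the coefficients, send $x$ to $\tau$, and reduce modulo $2$. Every $\rho_i$ kills $y$. For $d\in\F_2[t,t^{-1}]$, let $W(d)$ be the set of $w\in L$ such that
\[ \rho_i(w)=c+v_ij\ \text{ for all }i,\qquad\text{with}\quad\sum_iv_i=d\bar c, \]
for some $c,v_i\in\F_2[t,t^{-1}]$. This is a $\Z[x,y]$-submodule containing $2L+yL$. As $\F_2[x]$ is Euclidean, we can compute a list of $24m$ generators for it.

\begin{lem}\label{lem:orbit}
There is $u\in L^\times$ with $uW(0)=W(d)$ if and only if $d\in\operatorname{im}(1-\Psi)$.
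\end{lem}

\begin{proof}
Suppose \eqref{eq:ab} holds. A product of units $1+t^kj$ gives $u_r\in H^\times$ with $u_r\equiv1+f_rj\pmod 2$. For $u=(u_r)$ we have $\rho_i(u)=1+g_ij$ with $\sum g_i=d$. Since
\[ (1+g_ij)(c+v_ij)=c+(v_i+g_i\bar c)j, \]
we get $uW(0)\subseteq W(d)$ and $u^{-1}W(d)\subseteq W(0)$.

Conversely, let $uW(0)=W(d)$. Then $u\in W(d)$, because $1\in W(0)$. By \eqref{eq:units}, each component $u_r$ lies in $H^\times$. Modulo $2$ it equals $(1+f_rj)c_r$, with $c_r$ a power of $t$. Membership in $W(d)$ says that all $\alpha_r(c_r)$ and $\beta_r(c_r)$ equal one unit $c$, and that \eqref{eq:ab} holds after multiplication by $c$ on the right.
\end{proof}

\subsection{Proof of Proposition~\ref{pps:neg}}
\emph{Step 1: from submodules to modules.} We adapt an encoding of Gelfand and Ponomarev~\cite{GP}. Let $\ell_1,\dots,\ell_{k-1}$ be a $\Z[x,y]$-basis of $L$. Let $E(d)$ be the $\Z[x,y,z,X]$-module obtained from $L[z,X]$ by killing all forms of degree greater than $k$ in $z,X$, together with the forms
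\begin{equation}\label{eq:rel}
\ell z^k+\sum_{i=1}^{k-1}\ell\ell_i\,z^{k-i}X^i+wX^k,\qquad\ell\in L,\ w\in W(d).
\end{equation}
If $uW(0)=W(d)$ for a unit $u$, then left multiplication by $u$ induces $E(0)\cong E(d)$.

Conversely, an isomorphism $E(0)\to E(d)$ induces, modulo $(z,X)$, a $\Z[x,y]$-linear automorphism $\varphi$ of $L$. On forms of degree $k$, the isomorphism acts by applying $\varphi$ to the coefficients. So $\varphi$ matches the relations \eqref{eq:rel}. That is, $\varphi(\ell\ell_i)=\varphi(\ell)\ell_i$ and $\varphi(W(0))=W(d)$. The first equation shows that $\varphi$ is left multiplication by a unit. By Lemma~\ref{lem:orbit},
\begin{equation}\label{eq:E}
E(0)\cong E(d)\iff d\in\operatorname{im}(1-\Psi).
\end{equation}

\emph{Step 2: from modules to equivalence of matrices.} Put $D=\Z[x,y,z]$ and $G=D[X]/(X^{k+1})$. Each $E(d)$ is the cokernel of a computable matrix $a_d$ over $G$, whose size $\mu\times\nu$ does not depend on $d$. Let $\hat a_d=(a_d\oplus\mathbf 1_\mu\mid0)$, of size $\mu'\times\nu'$ with $\mu'=2\mu$ and $\nu'=2(\mu+\nu)$. It has the same cokernel.

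If $E(0)\cong E(d)$, then $\hat a_0$ and $\hat a_d$ are equivalent, by the following argument of Fitting. Let $f,f'$ be surjections from a free module $F$ onto the same module. Then $(f,0)$, $(f,f')$, $(0,f')$ and $(f',0)$ differ by automorphisms of $F\oplus F$. Apply this first to the two surjections from $G^\mu$ onto the cokernel. This identifies the images of $a_0\oplus\mathbf 1_\mu$ and $a_d\oplus\mathbf 1_\mu$. Then apply it to the two surjections from $G^{\nu+\mu}$ onto that common image.

\emph{Step 3: from equivalence to similarity.} Under the natural isomorphism
$\operatorname{Ext}^1_{D[X]}(G^{\nu'},G^{\mu'})=\Hom_G(G^{\nu'},G^{\mu'})$,
the matrix $\hat a_d$ defines an extension
\[ 0\to G^{\mu'}\to F(d)\to G^{\nu'}\to0 \]
in which multiplication by $X^{k+1}$ induces $\hat a_d$. Equivalent matrices give isomorphic modules. The module $F(d)$ is free over $D$ of rank $n_1=(k+1)(\mu'+\nu')$, and $X$ acts on the evident basis by a strictly triangular matrix. Moreover,
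\[ F(d)/X^{k+1}F(d)\cong E(d)\oplus G^{\nu'}. \]
Since $z^{k+1}$ kills $E(d)$, the $D$-torsion submodule of this quotient is $E(d)$. This stays true if copies of $D[X]/(X)$ are added to $F(d)$.

Let $\gamma_n$ be the matrix of $1+X$ on $F(t^n-1)$. We have shown that $\gamma_n\oplus\mathbf 1$ and $\gamma_0\oplus\mathbf 1$ are similar exactly when $E(t^n-1)\cong E(0)$. By \eqref{eq:E} and \eqref{eq:twist}, this happens exactly when $n\in\mc N$. \qed

\section{Proof of Theorem~\ref{thm:main}, and final remarks}\label{sec:final}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(i) Proposition~\ref{pps:app} decides whether $g$ and $g'$ are conjugate in $\GL_n(\Z[x])$. If they are, we find a conjugator by search. If its determinant is $1$, we are done. If it is $-1$, then $g$ and $g'$ are conjugate in $\SL_n(\Z[x])$ exactly when the centralizer algebra of $g$ has a unit of determinant $-1$. This can be read off modulo $(3,x)$, so Proposition~\ref{pps:cong} decides it.

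(ii) Take $n_0=n_1+1$, and pad the matrices of Proposition~\ref{pps:neg} with a non-empty identity block. Changing a sign in that block shows that similar matrices are conjugate in $\SL_n$. For $d>3$, set the additional variables to zero. This turns a conjugator over $\Z[x_1,\dots,x_d]$ into one over $\Z[x,y,z]$.
\end{proof}

The two proofs show where the remaining difficulty lies. For a matrix over $\Z[x_1,\dots,x_d]$, the centralizer algebra is split in the top dimension $d+1$. Orders in non-commutative division algebras occur among its quotients only in dimension at most $d$. For $d=1$, their unit groups are $S$-arithmetic, hence under control. For $d=3$, there is room for the two-dimensional order $H$ and for the additional variable in \eqref{eq:units}. That variable forces the same unit to appear under $\alpha_r$ and under $\beta_r$. For $d=2$, one meets two-dimensional orders such as $H$ without that variable, and we do not know how to control their units.

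\end{document}
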